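# Hunter–Saxton cusp formation for variational wave equations without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study small, smooth, compactly supported solutions of scalar variational wave equations in two and three space dimensions. This class contains the equation for planar director fields in a nematic liquid crystal. Earlier blow-up theorems for it assume plane or radial symmetry. We prove that, when the null condition fails, every nonzero datum of sufficiently small amplitude leads to gradient blow-up, and we determine the asymptotic lifespan. No symmetry or nondegeneracy of the data is needed. For generic data, the first singularities are finitely many $C^{3/5}$ cusps, and the rescaled solution converges there to the self-similar Hunter–Saxton profile.

## 1. Introduction

We study the Cauchy problem for the variational wave equation
$$
g^{\alpha\beta}(u)\,\partial_\alpha\partial_\beta u+\tfrac12\, g_u^{\alpha\beta}(u)\,\partial_\alpha u\,\partial_\beta u=0,\qquad (u,\partial_tu)|_{t=0}=\varepsilon(u_0,u_1), \tag{1.1}
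$$
for $x\in\mathbb R^d$, $d\in\{2,3\}$, and $t=x^0\ge0$. The matrix $g(u)$ is smooth and symmetric, $g(0)=\operatorname{diag}(-1,1,\dots,1)$, and $g_u=dg/du$. The data belong to $C_c^\infty(\{|x|<R\})$. Equation (1.1) is the Euler–Lagrange equation of $\int g^{\alpha\beta}(u)\partial_\alpha u\,\partial_\beta u\,dx\,dt$. Its best known instance is
$$
u_{tt}-c(u)\operatorname{div}\big(c(u)\nabla_x u\big)=0, \tag{1.2}
$$
which comes from the work of Hunter and Saxton [HS] on liquid crystals.

In one dimension the singularities of (1.2) are well understood. Glassey, Hunter and Zheng [GHZ] proved gradient blow-up, Bressan and Zheng [BZ] continued solutions past it, and generic singularities are described in [BHY, ACHS]. In higher dimensions, Li, Witt and Yin [LWY] proved blow-up and found the lifespan for small radial data when $d=2$. Hu and Wang [HW] constructed radial blow-up solutions of small energy. Du, Chen and Liu [DCL] proved almost global existence for a three-dimensional liquid crystal equation. The blow-up proofs above all use a reduction to one space variable. To our knowledge, it has remained open whether general small solutions blow up, and what their singularities look like.

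The theory of multidimensional shocks does not answer this question. If the factor $\frac12$ in (1.1) is replaced by $1$, the leading dynamics are those of the Burgers equation. For equations of Burgers type, blow-up without symmetry was proved by Alinhac [A1], Christodoulou [C2], Speck [S], and Ding, Witt and Yin [DWY]. If the factor is replaced by $0$, small solutions in three dimensions are global [L2]. The semilinear term in (1.1) therefore affects the dynamics at leading order.

In this paper we settle the question for (1.1) whenever the null condition fails. Our starting point is the work of Kim, Kwon and Shim [KKS] on the one-dimensional regularized Saint-Venant system. They treat the singular wave family as a perturbation of an explicit solution of the Hunter–Saxton (HS) equation, and they control the other family by its transversality to the first. We carry this idea over to several space dimensions.

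### 1.1. The asymptotic Hunter–Saxton equation

Write $x=r\omega$ with $\omega\in\mathbb S^{d-1}$, and set $\nu=(d-1)/2$. The symbol $\nabla$ denotes the gradient on the unit sphere. Let $u^{\rm lin}$ solve the linear wave equation with data $(u_0,u_1)$.

**Proposition 1.1** ([H, §6.2]). *For $r$ large and $r-t$ in a bounded set, $r^\nu u^{\rm lin}$ is a smooth function of $(r-t,\omega,1/r)$ up to $1/r=0$. Its value $F(a,\omega)$ at $r-t=a$, $1/r=0$ vanishes for $a\ge R$ and satisfies*
$$
|\partial_a^j\nabla^lF|\le C_{jl}\langle a\rangle^{-\nu-j}. \tag{1.3}
$$
*Moreover, $F\equiv0$ only if $u_0=u_1=0$.*

With $\hat\omega=(-1,\omega)$, define
$$
G(\omega)=\tfrac12g_u^{\alpha\beta}(0)\hat\omega_\alpha\hat\omega_\beta,\qquad k(a,\omega)=-\tfrac12G(\omega)F_a(a,\omega),\qquad \tau=\frac1{\max k}. \tag{1.4}
$$
The null condition is $G\equiv0$. If it fails and the data are nonzero, then $0<\tau<\infty$; see Appendix A.

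The ansatz $u\approx\varepsilon t^{-\nu}V(\sigma,\rho,\omega)$, with $\rho=r-t$ and $d\sigma=\varepsilon t^{-\nu}dt$, formally gives the HS equation
$$
V_{\sigma\rho}+G\big(VV_{\rho\rho}+\tfrac12V_\rho^2\big)=0,\qquad V|_{\sigma=0}=F. \tag{1.5}
$$
Its characteristic flow has Jacobian $(1-\sigma k)^2$, which first vanishes at $\sigma=\tau$.

### 1.2. The self-similar Hunter–Saxton profile

Define $\overline W:\mathbb R\to\mathbb R$ by
$$
\overline W\big(z+\tfrac23z^3+\tfrac15z^5\big)=-2\big(z+\tfrac13z^3\big),\qquad z\in\mathbb R. \tag{1.6}
$$
It solves $(1+\frac12\overline W')\overline W'+(\overline W+\frac52y)\overline W''=0$ and grows like $|y|^{3/5}$. Up to scaling, it is the profile of [KKY, KKS].

### 1.3. Main results

Let $T=T_\varepsilon$ be the lifespan of the smooth solution of (1.1), and let $[\,\cdot\,]_{C^\alpha}$ be the Hölder seminorm. We write $f_1\sim f_2$ if $f_1/f_2$ stays between two positive constants as $t\nearrow T$. These constants, and those in $\lesssim$, may depend on $\varepsilon$.

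**Theorem 1.2.** *Assume that $G\not\equiv0$ and $(u_0,u_1)\neq(0,0)$. For all sufficiently small $\varepsilon>0$, the lifespan is finite and the following hold.*

*(i) As $\varepsilon\to0$,*
$$
\varepsilon\log T_\varepsilon\to\tau\quad(d=3),\qquad 2\varepsilon\sqrt{T_\varepsilon}\to\tau\quad(d=2).
$$

*(ii) We have $|u|\le C\varepsilon$ and*
$$
\sup_{t<T}\,[u(t)]_{C^{1/2}(\mathbb R^d)}<\infty,\qquad \|\partial u(t)\|_{L^\infty}\sim(T-t)^{-1}.
$$

*(iii) The set $\mathcal S$ of points $x$ such that $\partial u$ is unbounded near $(T,x)$ is compact and nonempty. It lies in $\{\,||x|-T|\le C\,\}$, with $C$ independent of $\varepsilon$.*

The finer description requires the condition

> **(ND)** The Hessian of $k$ is negative definite wherever $k$ attains its maximum.

Appendix A shows that (ND) is generic.

**Theorem 1.3.** *Assume in addition (ND). For all sufficiently small $\varepsilon>0$, the set $\mathcal S$ is finite and the following hold.*

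*(i) $\sup_{t<T}[u(t)]_{C^{3/5}(\mathbb R^d)}<\infty$.*

*(ii) If $\alpha\in(\frac35,1]$ and $\Omega$ is an open set meeting $\mathcal S$, then*
$$
[u(t)]_{C^\alpha(\Omega)}\sim(T-t)^{-(5\alpha-3)/2}.
$$

*(iii) Let $x_*=|x_*|\omega_*\in\mathcal S$. There are local coordinates $\omega=\omega(\vartheta)$ with $\omega(0)=\omega_*$, a $C^2$ function $r_*(t,\vartheta)$ with $r_*(T,0)=|x_*|$, and constants $c_1>0$, $c_2\ne0$ such that*
$$
\frac{u\big(t,(r_*+c_1\Lambda^{5/2}y)\omega\big)-u(t,r_*\omega)}{\Lambda^{3/2}}\longrightarrow c_2\overline W(y)
$$
*locally uniformly in $y$, as $\Lambda:=T-t+|\vartheta|^2\to0$.*

*(iv) The solution extends continuously to $t=T$. For each $x_*\in\mathcal S$ there is $c_3\neq0$ such that*
$$
u(T,x_*+y\omega_*)-u(T,x_*)=(c_3+o(1))\operatorname{sgn}(y)|y|^{3/5}\quad\text{as }y\to0.
$$

### 1.4. Overview of the proofs

As in [KKS], we close a bootstrap around an explicit HS solution. To allow degenerate data, we use characteristic variables in place of similarity variables. The main unknowns are the square root $\mu$ of the characteristic Jacobian and $q=t\mu\,\partial_ru$. Because of the factor $\frac12$ in (1.1), the Riccati term cancels in the equation for $q$. The resulting system has smooth coefficients even at $\mu=0$.

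This system differs from the HS system by terms with a factor $1/t$, but those terms contain two additional derivatives. We handle them with an energy estimate of high order $N$. Transversality enters through the flux across the outgoing characteristic surfaces, which controls the tangential derivatives without any factor of $\mu$. The energy may grow like a power of $t$ and of the inverse time to blow-up. The essential point is that the power does not depend on $N$. Each integration in time then lowers the power by one at the cost of two derivatives, so the bootstrap closes for large $N$.

Several tools come from earlier work. The coordinates are those of Alinhac [A1]; see also Yu's geometric reduced system [Y]. The square root of the Jacobian is familiar for the HS equation [Le] and is related to the variables of [BZ]. The flux estimate is a form of Alinhac's ghost weight [A2]. The renormalization of the mean curvature of the wave fronts is due to [KR, C2], and the descent from a singular top-order estimate follows [C2, S].

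### 1.5. Blow-up for director fields

For (1.2) with $c(0)=1$ we have $G=c'(0)$. The theorems therefore apply whenever $c'(0)\ne0$.

For a planar director field $\mathbf n=(\cos u,\sin u,0)$ with $u=u(t,x_1,x_2)$, the Oseen–Frank Lagrangian is
$$
\tfrac12\big(u_t^2-K_1(\operatorname{div}\mathbf n)^2-K_3|\operatorname{curl}\mathbf n|^2\big),\qquad K_1,K_3>0.
$$
After rescaling $x_1$ and $x_2$, this gives (1.1) with $G=(K_3-K_1)(K_1K_3)^{-1/2}\omega_1\omega_2$. If $K_1=K_3$, the equation is linear. Otherwise every nonzero compactly supported planar perturbation of a uniform state blows up, once its amplitude is small enough.

### 1.6. Discussion

If $d=3$ and $G\equiv0$, small solutions are global by the theorems of Christodoulou [C1] and Klainerman [K]. Theorem 1.2 thus shows that, for (1.1) in three dimensions, the null condition is necessary and sufficient for small-data global existence.

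We do not treat the case $d=2$, $G\equiv0$, the full vector-valued Oseen–Frank system, or continuation beyond $T$.

*Plan of the paper.* Section 2 sets up the bootstrap and deduces the theorems. Section 3 closes the bootstrap near the light cone, and Section 4 controls the interior. The appendices discuss the conditions on the data and derive the transformed equations.

## 2. Stability estimates and proofs of the theorems

Our solutions will satisfy $|u|\le C\varepsilon$. We may therefore modify $g$ away from $u=0$ and assume that it is uniformly close to $g(0)$. We use the standard local theory.

**Lemma 2.1** (see [H, §6.4]). *Problem (1.1) has a unique smooth solution on $[0,T_\varepsilon)$. It vanishes in a neighborhood of $\{r\ge t+R\}$. If $T_\varepsilon<\infty$, then $|u|+|\partial u|+|\partial^2u|$ is unbounded. On any fixed time interval, the solution exists for small $\varepsilon$, and $u=\varepsilon u^{\rm lin}+O(\varepsilon^2)$ in every $C^j$.*

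### 2.1. Characteristic variables

Let $H(u,\zeta)$ be the root near $|\zeta|$ of $g^{\alpha\beta}(u)\xi_\alpha\xi_\beta=0$, where $\xi=(-H,\zeta)$. Then $H(0,\zeta)=|\zeta|$ and $H_u(0,\omega)=G(\omega)$.

Fix $A\ge1$ and $t_0\ge4A$, and put $\Sigma=[-3A,R]\times\mathbb S^{d-1}$. For $t\ge t_0$ and $(a,\omega)\in\Sigma$, define $\phi$ by
$$
r=t+a+\phi(t,a,\omega),\qquad \partial_t\phi=H\big(u(t,r\omega),\,\omega-r^{-1}\nabla\phi\big)-1,\qquad\phi|_{t=t_0}=0. \tag{2.1}
$$
This first-order equation has a unique local smooth solution, and the surfaces $a=\text{const}$ are characteristic. While $1+\phi_a>0$, we use $(s,a,\omega)$ as coordinates and set
$$
\begin{gathered}
s=\log t,\qquad s_0=\log t_0,\qquad\delta=1/t,\\
\mu=(1+\phi_a)^{1/2},\qquad v=tu,\qquad q=t\mu\,\partial_ru,\qquad U=(\phi,v,\mu-1,q).
\end{gathered}
$$
By Lemma 2.1, $U$ vanishes near $a=R$.

We regard $\nabla=(\nabla_1,\dots,\nabla_d)$ as a vector in $\mathbb R^d$. Then
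$$
\omega\cdot\nabla=0,\qquad\sum_i\nabla_i^2=\Delta_{\mathbb S},\qquad[\nabla_i,\nabla_j]=\omega_i\nabla_j-\omega_j\nabla_i,\qquad\int\nabla_if\,d\omega=(d-1)\int\omega_if\,d\omega.
$$
The *tangential* fields are $D=(D_0,\dots,D_d)=(\partial_s,\nabla)$. The letter $Z$ denotes any of these or $\partial_a$, and
$$
|f|_j=\sum_{|I|\le j}|Z^If|
$$
is a pointwise quantity. Each commutator $[Z,D]$ is a combination of tangential fields with smooth coefficients depending only on $\omega$.

The symbol $\Phi(\cdots)$ denotes a smooth function of $(\delta,a,\omega)$ and of the listed unknowns, which vanishes when those unknowns vanish. It may change from line to line. When the unknowns range over a bounded set, $\Phi$ is smooth for small $\delta$, including $\delta=0$.

**Lemma 2.2.** *The unknowns satisfy*
$$
\phi_a=\mu^2-1,\qquad v_a=\mu q, \tag{2.2}
$$
$$
\partial_s\phi=\mathcal H(\phi,v,\nabla\phi)=Gv+\delta\Phi(\phi,v,\nabla\phi), \tag{2.3}
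$$
$$
2L\mu=Gq+\delta\Phi(U,\nabla\phi), \tag{2.4}
$$
$$
2Lq=2(1-\nu)q+\delta\big(q\,\square_\gamma\phi-\mu\,\square_\gamma v\big)+\delta\Phi(U,D\phi,Dv). \tag{2.5}
$$
*Here $L=\partial_s+\delta b\cdot\nabla$ and $\square_\gamma=\gamma^{\alpha\beta}D_\alpha D_\beta$. The matrix $\gamma$ is symmetric and equals $g(0)+\delta\gamma_1$. Both $b$ and $\gamma_1$ are smooth functions of $(\delta,a,\omega,\phi,v,\nabla\phi)$, and*
$$
\frac{\partial\mathcal H}{\partial(\nabla\phi)}=-\delta b. \tag{2.6}
$$
*The function $\Phi$ in (2.3) vanishes to second order at $v=\nabla\phi=0$.*

The computation is in Appendix B. We write $h=\partial\mathcal H/\partial v$.

### 2.2. Bootstrap argument

Set
$$
\kappa(s)=\varepsilon t^{1-\nu},\qquad\sigma(s)=\int_{s_0}^s\kappa\,ds'=\varepsilon\int_{t_0}^t t'^{-\nu}dt'.
$$
The function $\kappa$ is nondecreasing. We always take $\varepsilon$ so small that $\kappa(s_0)\le1$. Then $\kappa\le1+\tau$ whenever $\sigma\le2\tau$.

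Dropping the terms with a factor $\delta$ in Lemma 2.2 gives the characteristic form of (1.5). Its solution is
$$
\bar q=\kappa F_a,\quad\bar\mu=1-\sigma k,\quad\frac{\bar v}\kappa=F+\sigma\int_a^RkF_a\,da',\quad\bar\phi=\sigma GF-\sigma^2\int_a^Rk^2\,da'. \tag{2.7}
$$
We measure the deviation from this solution by
$$
X=(X_1,X_2)=\Big(\frac q\kappa-F_a,\ \frac{\partial_s\mu}\kappa+k\Big).
$$

Let $n\ge10$ be an integer and let $0<\eta\le\min\{1,1/(16\tau)\}$. We call a nonempty interval $[s_0,s_1)$ *admissible* if:

- $e^{s_1}\le T_\varepsilon$ and $\sigma(s_1)\le2\tau$;
- $\phi$ is smooth on $[s_0,s_1)\times\Sigma$, with $1+\phi_a>0$;
- on that set,
$$
|X|_n\le\eta. \tag{2.8}
$$

**Lemma 2.3.** *On an admissible interval, for $j\le n$,*
$$
|q|_j\le C_j\kappa,\qquad|U|_j\le C_j\min\{1,\kappa s\},\qquad|\phi-\bar\phi|_j+\Big|\frac{v-\bar v}\kappa\Big|_j\le C_j\eta, \tag{2.9}
$$
*where $C_j$ depends only on $j$, $A$, $g$ and the data. At each $(a,\omega)$, either $\mu\ge\frac12$ on the whole interval, or*
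$$
k>\frac1{8\tau}\quad\text{and}\quad\partial_s\mu\le-\frac\kappa{16\tau}\quad\text{on the whole interval}. \tag{2.10}
$$
*In both cases,*
$$
\mu\ge\min\Big\{\frac12,\frac{\kappa(s)(s_1-s)}{16\tau}\Big\}. \tag{2.11}
$$

*Proof.* We have $q-\bar q=\kappa X_1$ and $\mu-\bar\mu=\int_{s_0}^s\kappa X_2\,ds'$. Hence $|q-\bar q|_j\le C_j\eta\kappa$ and $|\mu-\bar\mu|_j\le C_j\eta(\sigma+\kappa)$. Integrate (2.2) from $a=R$ and use $\sigma+\kappa\le C\min\{1,\kappa s\}$. This gives (2.9).

If $k\le1/(8\tau)$, then $\mu\ge1-2\tau(\frac1{8\tau}+\eta)\ge\frac12$. Otherwise (2.10) follows from (2.8). Integrating (2.10) over $[s,s_1)$, where $\mu>0$, gives (2.11). ∎

The next two propositions are proved in Sections 3 and 4, respectively.

**Proposition 2.4.** *Given $A$, there is $n\ge10$ with the following property. For every $\eta$ as above, if $t_0$ is sufficiently large and then $\varepsilon$ is sufficiently small, admissible intervals exist, and $|X|_n\le\eta/2$ on each of them.*

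**Proposition 2.5.** *Let $A$ be sufficiently large, and let $\eta$ be sufficiently small depending on $A$. Let $\varepsilon$ be sufficiently small depending also on $t_0$. On every admissible interval, the coordinates (2.1) cover $\{t-2A\le r\le t+R\}$, and*
$$
|u|+|\partial u|+|\partial^2u|\le C\varepsilon\qquad\text{for }r\le t-A.
$$

### 2.3. Proof of Theorem 1.2

Fix $A$ as in Proposition 2.5, large enough also that $k\le1/(8\tau)$ for $a\le-A$. Then choose $n,\eta,t_0,\varepsilon$, in this order, so that both propositions apply. Let $[s_0,s_1)$ be the union of all admissible intervals. It is admissible. Put $t_1=e^{s_1}$ and $\sigma_1=\sigma(s_1)$.

*Step 1: $\mu$ vanishes somewhere at time $t_1$.* By (2.9), $U$ extends to a $C^{n-1}$ function on $[s_0,s_1]\times\Sigma$. We have
$$
\mu(s_1)=1-\sigma_1\tilde k,\qquad\tilde k=k-\frac1{\sigma_1}\int_{s_0}^{s_1}\kappa X_2\,ds. \tag{2.12}
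$$
By (2.8), $|\tilde k-k|\le\eta$ and $\|\tilde k-k\|_{C^2}\le C\eta$. Since $\mu(s_1)\ge0$, it follows that $\sigma_1\le(\tau^{-1}-\eta)^{-1}<2\tau$.

Suppose that $\mu(s_1)>0$ on $\Sigma$. The coordinates (2.1) are then regular up to $t_1$, so $u,\partial u,\partial^2u$ are bounded for $r\ge t-2A$. Proposition 2.5 bounds them elsewhere. Hence $T_\varepsilon>t_1$.

The characteristic system of (2.1) now has smooth coefficients beyond $t_1$. By (2.9), its trajectories stay in a compact part of its domain up to $t_1$, so they extend a little further. Their projection to $\Sigma$ is the flow of the $C^1$ field $L$. This projection is a diffeomorphism at $t_1$, and hence at nearby times. Therefore $\phi$ extends smoothly beyond $t_1$. By Proposition 2.4, the bound (2.8) also persists, which contradicts maximality.

Thus $\mathcal Z=\{(a,\omega)\in\Sigma:\mu(s_1,a,\omega)=0\}$ is nonempty.

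*Step 2: blow-up and lifespan.* On $\mathcal Z$ we have (2.10), so $|F_a|$ is bounded below there independently of $\eta$. For small $\eta$, (2.8) gives $|q|\ge c\kappa$ on $\mathcal Z$. By (2.11) and the Lipschitz continuity of $\mu$, both $\min_\Sigma\mu$ and $\mu|_{\mathcal Z}$ are comparable to $t_1-t$ as $t\nearrow t_1$. The definition of $q$ and the chain rule (B.1) give
$$
\partial_ru=\frac{q}{t\mu},\qquad|\partial u|\lesssim\frac1\mu .
$$
With Proposition 2.5, this shows that $T_\varepsilon=t_1$ and $\|\partial u\|_{L^\infty}\sim(T-t)^{-1}$. It also shows that $\mathcal S$ is the image of $\mathcal Z$ under (2.1) at time $T$, which proves (iii). The bound $|u|\le C\varepsilon$ follows from Lemma 2.1, (2.9) and Proposition 2.5.

Since $\min\mu(s_1)=0$, (2.12) gives $|\sigma_1^{-1}-\tau^{-1}|\le\eta$. Here $\sigma_1=\varepsilon\log(T_\varepsilon/t_0)$ if $d=3$, and $\sigma_1=2\varepsilon(\sqrt{T_\varepsilon}-\sqrt{t_0})$ if $d=2$. Letting $\varepsilon\to0$ and then $\eta\to0$ proves (i).

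*Step 3: the Hölder bound.* Since $u$ is bounded, we need only compare points with $|x-x'|\le1$. By Proposition 2.5, we may assume that both lie in $\{r\ge t-2A\}$. Extend $U$ by zero to $a>R$.

At fixed $a$, both $u$ and $r$ are Lipschitz in $\omega$, uniformly in time. Moving $x$ at fixed $a$ to the ray through $x'$ therefore changes $x$ and $u$ by $O(|x-x'|)$. It suffices to consider two points on one ray, with labels $a<a'\le R$. By (2.2) and the Cauchy–Schwarz inequality,
$$
|x-x'|=\int_a^{a'}\mu^2,\qquad|u(x)-u(x')|\lesssim\int_a^{a'}\mu\le(a'-a)^{1/2}|x-x'|^{1/2}. \tag{2.13}
$$
This completes the proof of (ii). ∎

### 2.4. Proof of Theorem 1.3

*Step 1: the zeros of $\mu$.* By (2.12), $\mathcal Z$ is the set of maximum points of $\tilde k$. Under (ND), $k$ has finitely many maximum points. For small $\eta$, the function $\tilde k$ is uniformly concave in fixed coordinate balls around them and does not attain its maximum elsewhere. Hence $\mathcal Z$ is finite, and $\mu(s_1)$ has positive definite Hessian at each of its points.

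In particular, $\mu(s_1)\gtrsim\operatorname{dist}(\cdot,\mathcal Z)^2$. We also have $\mu\gtrsim T-t$ and $|\mu-\mu(s_1)|\lesssim T-t$. Therefore
$$
\mu\gtrsim T-t+\operatorname{dist}\big((a,\omega),\mathcal Z\big)^2. \tag{2.14}
$$

*Step 2: upper bounds.* For the two points in (2.13), the estimate (2.14) gives
$$
|x-x'|\gtrsim(a'-a)^5+(T-t)^2(a'-a).
$$
Inserting this into (2.13), we obtain, for $\frac35\le\alpha\le1$,
$$
|u(x)-u(x')|\lesssim\min\Big\{|x-x'|^{3/5},\frac{|x-x'|}{T-t}\Big\}\le|x-x'|^\alpha(T-t)^{-(5\alpha-3)/2}.
$$
This proves (i) and the upper bound in (ii).

*Step 3: the profile.* Let $(a_*,\omega_*)\in\mathcal Z$. At $(T,a_*,\omega_*)$, set
$$
\mu_1=-\partial_t\mu>0,\qquad\mu_2=\tfrac12\mu_{aa}>0,\qquad q_*=q\neq0.
$$
Complete the square in the Hessian of $\mu(s_1)$ and choose suitable local coordinates $\vartheta$. With an affine function $a_*(\vartheta)$ satisfying $a_*(0)=a_*$, the quadratic Taylor polynomial of $\mu(s_1)$ becomes
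$$
\mu_2(a-a_*(\vartheta))^2+\mu_1|\vartheta|^2.
$$
Let $r_*(t,\vartheta)$ be the value of $r$ at $a=a_*(\vartheta)$, and put $\ell=(\mu_1/\mu_2)^{1/2}$. For $a=a_*(\vartheta)+\ell\Lambda^{1/2}z$ with $z$ bounded, Taylor's formula gives
$$
\mu=\mu_1\Lambda(1+z^2)+O(\Lambda^{3/2}),\qquad q/t=q_*/T+O(\Lambda^{1/2}).
$$
Integrating (2.2), we find
$$
r-r_*=\mu_1^2\ell\,\Lambda^{5/2}\big(z+\tfrac23z^3+\tfrac15z^5+o(1)\big),
$$
$$
u-u(t,r_*\omega)=\frac{q_*\mu_1\ell}T\,\Lambda^{3/2}\big(z+\tfrac13z^3+o(1)\big).
$$
The first expression is increasing in $z$. Inverting it and using (1.6) proves (iii). Taking $\vartheta=0$ and $y=1$ gives the lower bound in (ii).

*Step 4: the final time.* Since $\mathcal Z$ is finite, $r$ is strictly increasing in $a$ also at $t=T$. Hence $u$ extends continuously. Finally, $\mu(s_1,a,\omega_*)=(\mu_2+o(1))(a-a_*)^2$, and integrating (2.2) gives (iv). ∎

## 3. Closure of the bootstrap assumption

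We now prove Proposition 2.4. Until Section 3.3, $n\ge10$ is arbitrary and
$$
N=2n-4.
$$
The constants $C$ and $c$ depend only on $A$, $g$ and the data. The constants $C_n$ may also depend on $n$. None of them depends on $\eta,t_0,\varepsilon$ or $s_1$. Since $\delta\le1/t_0$, we may make $\delta$ as small as we wish in terms of $n$. We write $\|\cdot\|$ for the norm of $L^2(\Sigma,da\,d\omega)$.

### 3.1. Preliminary estimates

**Lemma 3.1.** *If $\varepsilon$ is small enough depending on $t_0$ and $n$, then at $s=s_0$,*
$$
|U|_{N+2}\le C_n\kappa,\qquad|X|_N\le C_n/t_0.
$$
*In particular, admissible intervals exist when $t_0$ is large.*

*Proof.* Work on $t_0\le t\le2t_0$. The error terms below are measured in any fixed $C^j$, with constants that may depend on $t_0$. Put $F^\sharp=t^\nu u^{\rm lin}(t,(t+a)\omega)$.

By Lemma 2.1 and the method of characteristics, $\phi$ exists on this interval and $\phi=O(\varepsilon)$. Hence
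$$
v/\kappa=F^\sharp+O(\varepsilon),\qquad q/\kappa=F^\sharp_a+O(\varepsilon).
$$
Equation (2.3) gives $\partial_s\phi=Gv+O(\varepsilon^2)$, so $\partial_s\mu/\kappa=\frac12GF_a^\sharp+O(\varepsilon)$. Proposition 1.1 gives $|F^\sharp-F|_j\le C_j\delta$, with $C_j$ independent of $t_0$. Since $\phi=\mu-1=0$ at $s_0$, both bounds follow for small $\varepsilon$. ∎

From now on, fix an admissible interval and define
$$
m(s)=\max\Big\{1,\frac1{s_1-s}\Big\},\qquad\Theta=tm,\qquad p=\frac q\mu.
$$
Primes will denote $d/ds$. Almost everywhere,
$$
0\le m'\le m^2,\qquad1\le m\le(\log\Theta)'. \tag{3.1}
$$
By (2.8) and (2.9), $|q|+|Lq|+|L\mu|\le C\kappa(1+\delta s)\le C\kappa$. By (2.11), $\kappa/\mu\le Cm$. Consequently,
$$
|p|+\frac{|L\mu|}\mu\le Cm,\qquad|Lp|\le Cm^2. \tag{3.2}
$$

For $|I|\le N$, write $(\dot\phi,\dot v,\dot\mu,\dot q)=Z^IU$ and $\chi=\delta\mu\,\square_\gamma\dot\phi$. Commutator terms will be measured by
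$$
\mathcal M=|U|_N+\delta^{1/2}|D\phi|_N,\qquad\mathcal N=\mathcal M+\delta^{1/2}|Dv|_N+\delta\mu|D^2\phi|_N.
$$

**Lemma 3.2.** *For $|I|\le N$, with the convention $|q|_{-1}=0$,*
$$
\partial_a\dot v=\mu\dot q+q\dot\mu+S,\qquad|DS|\le C_n\mathcal M, \tag{3.3}
$$
$$
|L\dot\mu|\le C|\dot q|+C_n|q|_{|I|-1}+C_n\delta^{1/2}\mathcal M, \tag{3.4}
$$
$$
\big|2L\dot q+\delta\mu\,\square_\gamma\dot v\big|\le C|\dot q|+|p\chi|+C_n\delta^{1/2}\mathcal N, \tag{3.5}
$$
$$
|LD\dot\phi|\le C|D\dot v|+C_n\mathcal M, \tag{3.6}
$$
$$
\delta\mu\,\big|L\square_\gamma\dot\phi-h\,\square_\gamma\dot v\big|\le C_n\delta^{1/2}\mathcal N. \tag{3.7}
$$

*Proof.* We apply at most $N+2$ fields to smooth functions of $(U,\nabla\phi)$, and at most $N$ fields to smooth functions of $(U,DU,D^2U)$. Since $N=2n-4$, each resulting term has at most one factor with more than $n$ derivatives of $U$. The other factors are bounded by (2.9). Every expression that we differentiate vanishes at $U=0$, so a term with no factor of high order is $O(C_n|U|_n)$. A prefactor $\delta$ survives differentiation, because $Z\delta\in\{0,-\delta\}$.

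The function $S=Z^I(\mu q)-\mu\dot q-q\dot\mu$ involves at most $N-1$ derivatives of $U$. This proves (3.3).

The commutator $[Z^I,L]$, applied to $\mu$ or $q$, is bounded by $C_n\delta(|U|_N+|D\phi|_N)$. So is $Z^I$ applied to the last term of (2.4). Also $|Z^I(Gq)-G\dot q|\le C_n|q|_{|I|-1}$. This proves (3.4).

Applying $Z^I$ to the second-order terms of (2.5) gives the principal part
$$
\delta q\,\square_\gamma\dot\phi-\delta\mu\,\square_\gamma\dot v=p\chi-\delta\mu\,\square_\gamma\dot v.
$$
Since $|D^2f|_{N-1}\le C_n|Df|_N$, all other terms carrying $\delta$ are bounded by $C_n\delta(|U|_N+|D\phi|_N+|Dv|_N)$. This proves (3.5).

Next apply $D_\alpha Z^I$ to (2.3). By (2.6), the term in which all fields fall on $\nabla\phi$ combines with the left side to form $LD_\alpha\dot\phi$, up to commutators. Every derivative of $\mathcal H$ with respect to $\phi$ or $\nabla\phi$ carries a factor $\delta$. Thus
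$$
|LD_\alpha\dot\phi-hD_\alpha\dot v|\le C_n\big(|U|_N+\delta|D\phi|_N\big),
$$
which implies (3.6).

Finally apply $D_\alpha D_\beta Z^I$ to (2.3). A factor that receives $N+1$ of these fields receives at least one of $D_\alpha,D_\beta$. Hence
$$
|LD_\alpha D_\beta\dot\phi-hD_\alpha D_\beta\dot v|\le C_n\big(|U|_N+|Dv|_N+|D\phi|_N+\delta|D^2\phi|_N\big).
$$
Contract with $\gamma^{\alpha\beta}$, use $|L\gamma|\le C\delta$, and multiply by $\delta\mu$. This gives (3.7). ∎

### 3.2. The energy estimate

The next lemma provides the transversality estimate. Its flux term $\delta\|Dw\|^2$ contains no factor of $\mu$.

**Lemma 3.3.** *Let $w,P,S,f$ be smooth, vanish near $a=R$, and satisfy*
$$
w_a=\mu P+S,\qquad2LP+\delta\mu\,\square_\gamma w=f.
$$
*There is a function $\mathcal E(s)$, comparable to $\|P\|^2+\|\delta\mu Dw\|^2$ with constants independent of $n$, such that*
$$
\mathcal E'+c\,\delta\|Dw\|^2\le C\mathcal E+C\mathcal E^{1/2}\|f\|+C\delta\|DS\|^2. \tag{3.8}
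$$

*Proof.* Write $L=L^\alpha D_\alpha$, $w_\alpha=D_\alpha w$ and $Q=\gamma^{\alpha\beta}w_\alpha w_\beta$. The first equation gives
$$
\mu D_\alpha P=\partial_aw_\alpha-PD_\alpha\mu-D_\alpha S. \tag{3.9}
$$
Let $\equiv$ denote equality up to terms bounded by
$$
C\big(P^2+\delta^2|Dw|^2+\delta|DS||Dw|\big).
$$
These include all terms of size $\delta|P||Dw|$. The first derivatives of $L^\alpha$ and $\gamma^{\alpha\beta}$ are $O(\delta)$, and those of $\mu$ are $O(1)$.

Multiply the second equation by $P-\delta\mu Lw$. The four products on the left are
$$
\begin{aligned}
2P\,LP&\equiv D_\alpha(L^\alpha P^2),\\
\delta\mu P\,\square_\gamma w&\equiv D_\alpha(\delta\mu P\gamma^{\alpha\beta}w_\beta)-\tfrac12\partial_a(\delta Q),\\
-2\delta\mu\,Lw\,LP&\equiv-\partial_a\big(\delta(Lw)^2\big),\\
-\delta^2\mu^2Lw\,\square_\gamma w&\equiv-D_\alpha\big(\delta^2\mu^2(Lw\,\gamma^{\alpha\beta}w_\beta-\tfrac12L^\alpha Q)\big).
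\end{aligned}
$$
The second and third lines use (3.9). The fourth uses $D_\alpha w_\beta=D_\beta w_\alpha+O(|Dw|)$. Adding them gives
$$
D_\alpha J^\alpha-\partial_a\mathcal F\equiv(P-\delta\mu Lw)f,
$$
where $|J^\alpha|\le C(P^2+\delta^2\mu^2|Dw|^2)$ and
$$
\mathcal F=\delta\big((Lw)^2+\tfrac12Q\big)=\tfrac12\delta|Dw|^2\,(1+O(\delta)),
$$
$$
J^0=P^2-\delta\mu Pw_0+\tfrac12\delta^2\mu^2|Dw|^2+O(\delta)\big(P^2+\delta^2\mu^2|Dw|^2\big).
$$
For small $\delta$, $J^0$ is a uniformly positive definite form in $(P,\delta\mu Dw)$.

Set $\mathcal E=\int_\Sigma e^aJ^0$, and integrate the identity against $e^a$. The angular terms contribute $O(\mathcal E)$. Since $\mathcal F\ge0$ and $\mathcal F|_{a=R}=0$,
$$
-\int_\Sigma e^a\partial_a\mathcal F\ge\int_\Sigma e^a\mathcal F\ge c\,\delta\|Dw\|^2.
$$
This absorbs $C\delta^2\|Dw\|^2$ for small $\delta$. Young's inequality for the term $\delta|DS||Dw|$ completes the proof. ∎

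**Lemma 3.4.** *There is $\lambda_0\in\{\frac32,\frac52,\dots\}$, independent of $n$, such that for $t_0$ sufficiently large,*
$$
|U|_{N-2}\le C_n\,\kappa\,\Theta^{\lambda_0}. \tag{3.10}
$$

*Proof.* For $|I|\le N$, define
$$
P=\dot q+p\dot\mu,\qquad Y=\chi+2h\dot q.
$$
By (3.3), Lemma 3.3 applies with $w=\dot v$ and
$$
f=\big(2L\dot q+\delta\mu\,\square_\gamma\dot v\big)+2(Lp)\dot\mu+2pL\dot\mu. \tag{3.11}
$$
Let $\mathcal E_I$ be the corresponding energy, and put
$$
E_I=\mathcal E_I+\|m\dot\mu\|^2+\|Y\|^2+\|\delta^{1/2}D\dot\phi\|^2,\qquad K_I=\delta\|D\dot v\|^2.
$$
Let $E$ and $K$ be the sums over $|I|\le N$, and let $E_{<I}=\sum_{|I'|<|I|}E_{I'}$.

*Step 1: coercivity.* We claim that
$$
\|\dot q\|^2+\|\chi\|^2\le CE_I,\qquad\|\mathcal M\|^2\le C_nE,\qquad\|\mathcal N\|^2\le C_n(E+K). \tag{3.12}
$$
The first bound follows from the definitions and (3.2). For the second, it remains to control $\dot\phi$ and $\dot v$. This is done by applying $Z^I$ to (2.2) and integrating from $a=R$.

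For the third, we must estimate $\delta\mu D^2\dot\phi$. By (3.6) and $\partial_s=L-\delta b\cdot\nabla$,
$$
\|\delta\mu\,\partial_sD\dot\phi\|\le C_n(E+K)^{1/2}+C\delta\|\delta\mu D^2\dot\phi\|.
$$
Since $\square_\gamma=-\partial_s^2+\Delta_{\mathbb S}+O(\delta)D^2$ and $\chi$ is controlled, $\|\delta\mu\Delta_{\mathbb S}\dot\phi\|$ obeys the same bound. Apply the $H^2$ estimate on the sphere to $\mu\dot\phi$. As $|\mu|_2\le C$, this gives
$$
\|\mu\nabla^2\dot\phi\|\le C\big(\|\mu\Delta_{\mathbb S}\dot\phi\|+\|\nabla\dot\phi\|+\|\dot\phi\|\big).
$$
Absorbing the term $C\delta\|\delta\mu D^2\dot\phi\|$ proves (3.12).

*Step 2: the source terms.* The definition of $Y$ gives the identity
$$
LY=\Big(\frac{L\mu}\mu-1\Big)\chi+\delta\mu\big(L\square_\gamma\dot\phi-h\square_\gamma\dot v\big)+h\big(2L\dot q+\delta\mu\square_\gamma\dot v\big)+2(Lh)\dot q. \tag{3.13}
$$
The second derivatives of $\dot v$ occur only in the combinations estimated in (3.5) and (3.7). Also $|h|+|Lh|\le C$. Combining (3.1), (3.2), Lemma 3.2 and (3.11)–(3.13), we obtain
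$$
\begin{aligned}
&\|f\|+\|L(m\dot\mu)\|+\|LY\|+\|L(\delta^{1/2}D\dot\phi)\|\\
&\qquad\le CmE_I^{1/2}+CK_I^{1/2}+C_nmE_{<I}^{1/2}+C_n\delta^{1/2}\big(mE^{1/2}+K^{1/2}\big).
\end{aligned} \tag{3.14}
$$
No factor $m$ multiplies $K^{1/2}$. Indeed, the only remainder multiplied by $p$ or $m$ is the one in (3.4), and it involves $\mathcal M$ rather than $\mathcal N$.

*Step 3: summation.* For any smooth $\psi$, integration by parts on the sphere gives
$$
\frac d{ds}\|\psi\|^2\le C\|\psi\|^2+2\|\psi\|\|L\psi\|.
$$
Use this for the last three terms of $E_I$, and use (3.8) for the first. By (3.14) and Young's inequality,
$$
E_I'+cK_I\le C_0\,mE_I+C_nmE_{<I}+C_n\delta^{1/2}(mE+K),
$$
where $C_0$ is independent of $n$.

Multiply by $\theta^{|I|}$ and sum, writing $\widehat E=\sum_I\theta^{|I|}E_I$. First choose $\theta=\theta(n)>0$ so small that the terms with $E_{<I}$ contribute at most $m\widehat E$. Then choose $t_0$ so large that the last terms contribute at most $m\widehat E+c\sum_I\theta^{|I|}K_I$. We obtain
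$$
\widehat E'\le(C_0+2)\,m\widehat E.
$$
Choose $\lambda_0\in\{\frac32,\frac52,\dots\}$ with $2\lambda_0\ge C_0+2$. Lemma 3.1 gives $\widehat E(s_0)\le C_n\kappa(s_0)^2m(s_0)^2$. By (3.1),
$$
\widehat E(s)\le\widehat E(s_0)\Big(\frac{\Theta(s)}{\Theta(s_0)}\Big)^{2\lambda_0}\le C_n\kappa^2\Theta^{2\lambda_0}.
$$
Since $\dim\Sigma\le3$, we have $H^2(\Sigma)\subset L^\infty(\Sigma)$. Now (3.10) follows from (3.12). ∎

### 3.3. Proof of Proposition 2.4

Since $\kappa'=(1-\nu)\kappa$, equations (2.5) and (2.4) give
$$
\partial_sX_1=\frac\delta\kappa\Phi(U,DU,D^2U),\qquad X_2=\tfrac12GX_1+\frac\delta\kappa\Phi(U,DU).
$$
Therefore, for $j\le N-4$,
$$
|\partial_sX|_j\le C_n\frac\delta\kappa|U|_{j+2}. \tag{3.15}
$$

Suppose that $|U|_{j+2}\le C_n\kappa\Theta^\lambda$ for some $\lambda\in\{\frac12,\frac32,\dots,\lambda_0\}$. Note that $\delta\Theta^\lambda=m\Theta^{\lambda-1}$. Integrating (3.15), and using Lemma 3.1 and (3.1), we get
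$$
|X|_j\le\frac{C_n}{t_0}+C_n\int_{s_0}^s\Theta^{\lambda-1}\,d\log\Theta\le
\begin{cases}
C_n\Theta^{\lambda-1},&\lambda\ge\frac32,\\
C_nt_0^{-1/2},&\lambda=\frac12.
\end{cases} \tag{3.16}
$$
If $\lambda\ge\frac32$, we recover $U$ from (2.2) and the identities
$$
q=\kappa(F_a+X_1),\qquad\mu-1=\int_{s_0}^s\kappa(X_2-k)\,ds'.
$$
By (3.1), $\int_{s_0}^s\kappa\Theta^{\lambda-1}ds'\le2\kappa\Theta^{\lambda-1}$. In each differentiated product in (2.2), the factor of lower order is bounded by (2.9). Hence
$$
|U|_j\le C_n\kappa\Theta^{\lambda-1}.
$$
We have lowered the exponent by one at the cost of two derivatives.

Start from (3.10) and repeat this step $\lambda_0-\frac12$ times. The second case of (3.16) then gives
$$
|X|_{N-3-2\lambda_0}\le C_nt_0^{-1/2}.
$$
Because $\lambda_0$ does not depend on $n$, we may take $n=2\lambda_0+7$. Then $N-3-2\lambda_0=n$. For $t_0$ sufficiently large, $|X|_n\le\eta/2$. ∎

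## 4. Estimates in the interior

We prove Proposition 2.5. In this section the constants $C_*$ depend only on $g$ and the data. In particular, they are independent of $A$.

Let $\Gamma$ denote any of the fields
$$
\partial_\alpha,\qquad x_i\partial_j-x_j\partial_i,\qquad t\partial_i+x_i\partial_t,\qquad t\partial_t+r\partial_r.
$$
We use the following standard inequalities [H, Ch. VI], [L1]:
$$
\langle t-r\rangle|\partial f|+t\sum_i|(\partial_i+\omega_i\partial_t)f|\le C_*\sum_\Gamma|\Gamma f|, \tag{4.1}
$$
$$
t^\nu\langle t-r\rangle^{1/2}|f|\le C_*\sum_{|I|\le2}\|\Gamma^If(t)\|_{L^2(\mathbb R^d)}, \tag{4.2}
$$
$$
\|f/(t-r)\|_{L^2}\le2\|\partial_rf\|_{L^2}\quad\text{if }\operatorname{supp}f\subset\{r<t\}. \tag{4.3}
$$

*Step 1: the layer $A\le t-r\le2A$.* By (1.3) and (2.7), the functions $\bar\phi$ and $\bar v/\kappa$ remain bounded by $C_*$ after applying up to five of the fields $\partial_s,\nabla_i,\langle a\rangle\partial_a$. By (2.9), the same is true of $\phi$ and $v/\kappa$, once $\eta$ is small depending on $A$.

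In particular, $|\phi|\le C_*$ and $|\phi_a|\le C_*\langle a\rangle^{-1}$. For large $A$, the coordinates therefore cover $\{t-2A\le r\le t+R\}$. In the layer we have $a\le-A/2$, $\frac12\le\mu^2\le2$ and $1\le t/r\le2$.

By (B.1), each $\Gamma$ is there a combination of $\partial_s,\nabla_i,a\partial_a$. Its coefficients are smooth functions of the uniformly bounded quantities $\omega,\delta,t/r,1/a,\phi,\mu^{-2},D\phi$. Since $u=\varepsilon t^{-\nu}v/\kappa$, we conclude that
$$
|\Gamma^Iu|\le C_*\varepsilon t^{-\nu}\qquad\text{for }A\le t-r\le2A,\quad|I|\le5. \tag{4.4}
$$

*Step 2: pointwise bounds.* On $\{r\le t-A\}$, define
$$
\mathcal I(t)^2=\sum_{|I|\le4}\int_{r\le t-A}|\partial\Gamma^Iu|^2dx,\qquad B_j=\sum_{|I|\le j}\Big(|\partial\Gamma^Iu|+\frac{|\Gamma^Iu|}{t-r}\Big).
$$
Let $\tilde u=\psi((t-r)/A)u$, where $\psi$ is smooth, vanishes on $(-\infty,1]$, and equals $1$ on $[2,\infty)$. The $\Gamma$-derivatives of the cutoff are bounded independently of $A$. By (4.1) and (4.4),
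$$
\|\partial\Gamma^I\tilde u\|_{L^2}\le C_*(\mathcal I+\varepsilon),\qquad|I|\le4.
$$
Apply (4.3) to $\Gamma^I\tilde u$. For $|I|\le2$, apply (4.2) to $\partial\Gamma^I\tilde u$ and integrate the result in $r$. Using (4.4) inside the layer, we obtain
$$
\|B_4\|_{L^2(r\le t-A)}\le C_*(\mathcal I+\varepsilon),\qquad B_2\le C_*(\mathcal I+\varepsilon)\,t^{-\nu}(t-r)^{-1/2}. \tag{4.5}
$$

*Step 3: the energy inequality.* Suppose for the moment that $\mathcal I\le\varepsilon^{1/2}$. For small $\varepsilon$, (4.5) gives $|\Gamma^Iu|\le1$ when $|I|\le2$.

Commute (1.1) with $\Gamma^I$, $|I|\le4$. The quasilinear error terms have the form
$$
\Gamma^{I_1}(g(u)-g(0))\,\partial^2\Gamma^{I_2}u,\qquad|I_1|+|I_2|\le4,\quad|I_2|\le3.
$$
By (4.1), each is bounded by $C_*B_{|I_1|}B_{|I_2|+1}\le C_*B_2B_4$. The semilinear terms obey the same bound. When at least three fields fall on $g_u(u)$, this uses $(t-r)B_1\le C_*$. Thus $w=\Gamma^Iu$ satisfies
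$$
|g^{\alpha\beta}(u)\partial_\alpha\partial_\beta w|\le C_*B_2B_4.
$$

Multiply by $\partial_tw$ and integrate over $\{r\le t-A\}$. The boundary integrand on $r=t-A$ is
$$
\tfrac12\sum_i|(\partial_i+\omega_i\partial_t)w|^2+O(|u||\partial w|^2).
$$
By (4.1) and (4.4), its integral is at most $C_*\int(\varepsilon^2t^{-2}+\varepsilon^3t^{-\nu})dt\le C_*\varepsilon^2$, because $\sigma\le2\tau$. Lemma 2.1 and energy conservation for $\Gamma^Iu^{\rm lin}$ give $\mathcal I(t_0)\le C_*\varepsilon$ for small $\varepsilon$. Hence
$$
\mathcal I(t)^2\le C_*\varepsilon^2+C_*A^{-1/2}\int_{t_0}^tt'^{-\nu}(\mathcal I+\varepsilon)^3\,dt'.
$$

Let $M^2=4C_*$, with the constant from this inequality. As long as $\mathcal I\le M\varepsilon$, the right side is at most
$$
C_*\big(1+2\tau A^{-1/2}(M+1)^3\big)\varepsilon^2,
$$
which is at most $\frac12M^2\varepsilon^2$ for large $A$. By continuity, $\mathcal I\le M\varepsilon\le\varepsilon^{1/2}$ on the whole admissible interval. Since $\nu\ge\frac12$, (4.5) now gives Proposition 2.5. ∎

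## Appendix A. The conditions on the initial data

Assume that $G\not\equiv0$ and that the data are nonzero.

*The number $\tau$ is positive and finite.* The function $G$ is real analytic on the sphere, so it is nonzero on a dense open set. By Proposition 1.1, there is $\omega$ with $G(\omega)\neq0$ and $F(\cdot,\omega)\not\equiv0$. Since $F\to0$ as $a\to\pm\infty$, the derivative $F_a(\cdot,\omega)$ takes both signs. Thus $k$ is positive somewhere, and it attains its maximum by (1.3).

*Condition (ND) is generic.* It is preserved by perturbations of $F_a$ that are small in $C^2_b$. We show that it can be achieved by an arbitrarily small perturbation of the data.

The map $(u_0,u_1)\mapsto F_a$ extends to a constant multiple of a unitary map from the energy space onto $L^2(\mathbb R\times\mathbb S^{d-1})$ [F]. It intertwines the free evolution and rotations with translations in $a$ and rotations in $\omega$. Averaging against a smooth compactly supported kernel on $\mathbb R\times SO(d)$ preserves $C_c^\infty$ data and maps $L^2$ boundedly into $C^2_b$. It follows that every function in $C_c^\infty(\mathbb R\times\mathbb S^{d-1})$ is a $C_b^2$ limit of functions $F_a$ coming from $C_c^\infty$ data.

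On the compact set $\{k\ge1/(2\tau)\}$ we have $G\neq0$. We can therefore choose finitely many $C_c^\infty$ data whose functions $k_j$, defined as in (1.4), have differentials spanning the cotangent space at each point of this set. By the parametric form of Sard's theorem, for almost every small vector $(\theta_j)$, all critical points of $k+\sum_j\theta_jk_j$ in $\{k>1/(2\tau)\}$ are nondegenerate. These include all of its maximum points, so the perturbed data satisfy (ND).

## Appendix B. Proof of Lemma 2.2

Put $\varrho=t/r=(1+\delta(a+\phi))^{-1}$ and $\Pi=\mathrm{Id}-\omega\otimes\omega$. Let $\widetilde D_0=\delta\partial_s$ and $\widetilde D_i=\delta\varrho\nabla_i$. The chain rule expresses the Cartesian derivatives as
$$
\partial_\alpha=\xi_\alpha\partial_r+\widetilde D_\alpha,\qquad\partial_r=\mu^{-2}\partial_a,\qquad\xi_\alpha=\hat\omega_\alpha-\widetilde D_\alpha\phi. \tag{B.1}
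$$
In particular, (2.2) holds.

By (2.1), $\xi=(-H(u,\zeta),\zeta)$ with $\zeta=\omega-r^{-1}\nabla\phi$. Let $\xi^\alpha=g^{\alpha\beta}\xi_\beta$, so that $\xi^0=1+O(\delta)$. Differentiating the equation that defines $H$ gives
$$
\xi^i=\xi^0H_{\zeta_i},\qquad g_u^{\alpha\beta}\xi_\alpha\xi_\beta=2\xi^0H_u. \tag{B.2}
$$
Set $\widetilde L=\widetilde D_0+H_{\zeta_i}\widetilde D_i$ and $L=t\widetilde L$.

*The equation for $\phi$.* Equation (2.1) reads $\partial_s\phi=\mathcal H(\phi,v,\nabla\phi)$, where
$$
\mathcal H(\phi,v,y)=\delta^{-1}\big(H(\delta v,\omega-\delta\varrho\Pi y)-1\big).
$$
We have $H_\zeta(0,\omega)=\omega$ and $\Pi\omega=0$. Taylor's formula therefore gives (2.3), with a remainder vanishing to second order. It also shows that $b=\delta^{-1}\varrho\Pi H_\zeta$ is smooth up to $\delta=0$. Then $L=\partial_s+\delta b\cdot\nabla$, the identity (2.6) holds, and $h=H_u=G+\delta\Phi(\phi,v,\nabla\phi)$.

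*The equation for $\mu$.* Write $u_r=\partial_ru$. Differentiating (2.1) in $a$ gives
$$
2\widetilde L\mu=\mu\big(H_uu_r+r^{-2}H_\zeta\cdot\nabla\phi\big). \tag{B.3}
$$
Multiplication by $t$ yields (2.4).

*The equation for $q$.* We have $\partial_r\partial_0u=\partial_0u_r$ and
$$
\partial_r\partial_iu=\partial_iu_r-r^{-2}(\nabla_iu-u_r\nabla_i\phi).
$$
Using (B.1), (B.2) and $\xi^\alpha\xi_\alpha=0$, we find
$$
\begin{aligned}
g^{\alpha\beta}\partial_\alpha\partial_\beta u&=\xi^\beta\partial_r\partial_\beta u+g^{\alpha\beta}\widetilde D_\alpha(\xi_\beta u_r+\widetilde D_\beta u)\\
&=\xi^0\big(2\widetilde Lu_r-r^{-2}H_\zeta\cdot(\nabla u-u_r\nabla\phi)\big)+u_rg^{\alpha\beta}\widetilde D_\alpha\xi_\beta+g^{\alpha\beta}\widetilde D_\alpha\widetilde D_\beta u,
\end{aligned}
$$
and
$$
\tfrac12g_u^{\alpha\beta}\partial_\alpha u\,\partial_\beta u=\xi^0H_uu_r^2+u_r\,g_u(\xi,\widetilde Du)+\tfrac12g_u(\widetilde Du,\widetilde Du).
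$$
Add these identities and multiply by $\mu$. By (B.3),
$$
\mu\big(2\widetilde Lu_r+H_uu_r^2+r^{-2}u_rH_\zeta\cdot\nabla\phi\big)=2\widetilde L(\mu u_r).
$$
This is where the factor $\frac12$ in (1.1) is used. We obtain
$$
\begin{aligned}
2\xi^0\widetilde L(\mu u_r)&+\mu u_r\Big(r^{-1}g^{ij}\Pi_{ij}-g^{\alpha\beta}\widetilde D_\alpha\widetilde D_\beta\phi+g_u(\xi,\widetilde Du)\Big)\\
&+\mu\Big(g^{\alpha\beta}\widetilde D_\alpha\widetilde D_\beta u+\tfrac12g_u(\widetilde Du,\widetilde Du)-\xi^0r^{-2}H_\zeta\cdot\nabla u\Big)=0.
\end{aligned}
$$
Substitute $u=\delta v$ and $\mu u_r=\delta q$, and multiply by $t^2/\xi^0$. Define
$$
\gamma^{00}=g^{00}/\xi^0,\qquad\gamma^{0i}=\gamma^{i0}=\varrho g^{0i}/\xi^0,\qquad\gamma^{ij}=\varrho^2g^{ij}/\xi^0.
$$
Since $\operatorname{tr}\Pi=2\nu$, the three groups of terms become
$$
2(Lq-q),\qquad2\nu q-\delta q\,\square_\gamma\phi+\delta\Phi(U,D\phi,Dv),\qquad\delta\mu\,\square_\gamma v+\delta\Phi(U,D\phi,Dv).
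$$
Their sum is zero, which is (2.5). ∎
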